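\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\newcommand{\dm}{\,d\mathfrak m}
\newcommand{\dd}{\mathfrak d}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title[Non-equilibrium steady states of the Boltzmann equation]{Global stability of non-equilibrium steady states for the Boltzmann equation with inflow boundary data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks

\begin{abstract}
We study the hard-sphere Boltzmann equation in a bounded three-dimensional domain, driven out of equilibrium by an incoming distribution close to a Maxwellian. Steady states of this kind have been known to be unique and stable only among nearby solutions. We prove that the steady state attracts, in $L^1$, every renormalized solution satisfying the entropy inequalities given by the DiPerna--Lions construction. The initial datum may have arbitrarily large mass, energy and entropy, and the condition on the boundary datum does not depend on it. In particular, the steady state is unique in the large. The result also covers time-dependent inflow. The proof combines a Lyapunov functional containing a momentum corrector with a new inequality, which bounds the collision rate of the dilute part of a gas by the energy and the entropy production, independently of the density.
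\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
In this paper we determine the large-time behavior of large solutions to the Boltzmann equation when the boundary keeps the gas out of equilibrium. Let $\Omega\subset\R^3$ be a bounded connected open set with smooth boundary and outer normal $n$, and let $\Sigma_\pm:=\{(x,v)\in\partial\Omega\times\R^3:\pm v\cdot n>0\}$. The problem reads
\begin{equation}\label{BE}
\begin{aligned}
&TF:=\partial_tF+v\cdot\nabla_xF=Q(F,F),\qquad (x,v)\in\Omega\times\R^3,\\
&F|_{\Sigma_-}=g,
\end{aligned}
\end{equation}
with initial datum $F|_{t=0}=F_0$. Here $Q=Q^+-Q^-$ is the hard-sphere collision operator,
\[
Q^+(F_1,F_2)=\iint|v-v_*|F_1(v')F_2(v_*')\,d\sigma dv_*,\qquad Q^-(F_1,F_2)=F_1\,\nu(F_2),
\]
where $\nu(F)=\int|v-v_*|F(v_*)\,dv_*$, the measure $d\sigma$ is the uniform probability on $\mathbb S^2$, and
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
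\]
With $M=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $\jv^2=1+|v|^2$, we assume that the measurable function $g$ satisfies
\begin{equation}\label{g}
|\log(g/M)|\le\delta_0\jv^2\quad\text{on }\R\times\Sigma_-.
\end{equation}
The standard example is a vapor enclosed by its condensed phase \cite{So}. There $g$ is a Maxwellian whose density, velocity and temperature vary along the wall, and \eqref{g} holds when these variations are small. The gas evaporates from some parts of the wall and condenses on others, so its steady state carries currents and produces entropy.

We recall what is known. Non-equilibrium steady states near a Maxwellian go back to Guiraud \cite{Gu}. Guo \cite{Guo} developed an $L^\infty$ theory in bounded domains which includes the inflow condition. For non-isothermal walls, steady states and their local stability were studied by Esposito, Guo, Kim and Marra \cite{EGKM}, and recently by Medina \cite{Me}. Duan, Huang, Wang and Zhang \cite{DHWZ} allow perturbations of large amplitude, provided they are small in an integral norm. In all these works, uniqueness and stability hold in a neighborhood of the steady state. Large stationary solutions were constructed by Arkeryd and Nouri \cite{AN2} for a truncated collision kernel, without uniqueness or stability.

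For large initial data one has the renormalized solutions of DiPerna and Lions \cite{DL,DL2}, extended to bounded domains in \cite{Ha,Mi,JZ}. Their asymptotic behavior has been studied when the boundary condition is compatible with a Maxwellian \cite{De,Li,AN1}, and rates are known under uniform a priori bounds on the solution \cite{DV,HJ,Lee}. These results rest on the decrease of the entropy. Under \eqref{g} the $H$-theorem only says that the entropy grows at most linearly in time. To our knowledge, it has been open whether large solutions stay bounded in entropy, whether they converge, and whether there are other steady states far from $M$. For the Navier--Stokes--Fourier system, the corresponding question was answered by Feireisl, Lu and Sun \cite{FLS}.

Here we answer these three questions for \eqref{BE}--\eqref{g}. The method is the one used by Choi and Kwon \cite{CK} for a pressureless gas coupled to a viscous compressible fluid. Their energy dissipation does not control the fluid density. They subtract from the energy a small multiple of the momentum tested against a vector field of prescribed divergence. The pressure then supplies the missing dissipation, with no lower bound on the densities, while the pressureless phase is controlled through its coupling to the fluid.

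In an open vessel the vector field need not be tangent to the wall, and we take it to be $x$. This is also the classical virial multiplier; compare \cite{LP}. Let $G$ be the small solution, and let $\Phi$ be a Gaussian lying above it. Our Lyapunov functional has the form
\begin{equation}\label{Lyap}
\mathcal E^\lambda=\iint\Big(F\log\frac FG-F+G+(F-\Phi)_+\log\frac GM-\lambda\,(x\cdot v)\,\Theta\Big)dvdx,
\end{equation}
where $\Theta$ is the sum of the excess $(F-\Phi)_+$ and a truncated quadratic function of $F/G-1$. The corrector produces the dissipation $\lambda\iint|v|^2\Theta$, which contains the pressure of the excess.

The obstacle is that the excess may form cold and very dense clumps. These play the role of the pressureless phase: the corrector does not see them, yet they make the collision frequency arbitrarily large. We control their coupling to the rest of the gas by the inequality
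\begin{equation}\label{key}
\int_{\{F<\Phi\}}\jv^2\big(Q^+(F,F)+Q^-(F,F)\big)\,dv\le C\big(E(F)+D(F)\big),
\end{equation}
where $E(F)=\int|v|^2F\,dv$ and $D(F)$ is the entropy production. The density does not appear on the right. We believe that \eqref{key} is new. Its proof uses a cancellation in the spirit of \cite{ADVW}. The practice of truncating $F$ and bounding the resulting defects by the entropy production comes from the theory of hydrodynamic limits \cite{GS}.

We now fix the notation. We write $F_*=F(v_*)$, $F'=F(v')$, $F_*'=F(v_*')$, $Q(F)=Q(F,F)$, and
\[
a=FF_*,\qquad a'=F'F_*',\qquad d\mathfrak m=|v-v_*|\,dv\,dv_*d\sigma .
\]
The measure $\mathfrak m$ is invariant under exchanging the two particles, and under exchanging primed and unprimed velocities. For $y,z\ge0$ let
\[
h(y|z)=y\log\frac yz-y+z,\qquad j(y,z)=h(y|z)+h(z|y)=(y-z)\log\frac yz .
\]
Then $D(F)=\frac14\int j(a,a')\dm$ and $H(F|G)=\iint h(F|G)\,dvdx$. We shall use the elementary inequalities
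\begin{equation}\label{elem}
\begin{gathered}
(\sqrt y-\sqrt z)^2\le h(y|z),\qquad (y-z)^2\le j(y,z)\max(y,z),\\
y\log L\le2j(y,z)\quad\text{if } y\ge Lz\text{ and }L\ge2.
\end{gathered}
\end{equation}
Unless stated otherwise, $c$ and $C$ are positive constants depending only on $\Omega$.

\begin{definition}\label{def}
Let $F_0\ge0$ and $H(F_0|M)<\infty$. A nonnegative $F\in C([0,\infty);L^1(\Omega\times\R^3))$ is an \emph{entropy solution} of \eqref{BE} if the following hold.

(i) On almost every maximal characteristic segment in $(0,\infty)\times\Omega\times\R^3$, the functions $Q^\pm(F,F)$ are integrable, $F$ is absolutely continuous with $TF=Q(F)$, and $F$ starts from the value given by $F_0$ or $g$. The end values define the trace on $\Sigma_+$.

(ii) For all $\lambda\in[0,1]$ and $t\ge0$, the function $h_\lambda=h(F|M)-\lambda(x\cdot v)F$ satisfies
\begin{equation}\label{ent}
\iint h_\lambda(t)+\int_0^t\!\!\int_\Omega\big(D(F)+\lambda E(F)\big)+\int_0^t\!\!\iint_{\partial\Omega\times\R^3}h_\lambda\,v\cdot n\le\iint h_\lambda(0).
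\end{equation}
\end{definition}

Condition (i) is the mild formulation, which is equivalent to the renormalized one \cite{DL}. For $\lambda=0$, \eqref{ent} is the usual entropy inequality. For $\lambda>0$ it is the same inequality relative to the local Maxwellian $Me^{\lambda x\cdot v}$. The DiPerna--Lions construction yields an entropy solution for every $F_0$ as above; see Appendix \ref{appA}.

\begin{theorem}\label{main}
There exist $\delta_0>0$ and $C$, depending only on $\Omega$, with the following property. If $g$ satisfies \eqref{g}, then \eqref{BE} has a solution $G$, defined for all $t\in\R$ and lying between two Gaussians, which is stationary if $g$ is, and time-periodic with the same period if $g$ is. Every entropy solution $F$ satisfies, with $H_0=H(F_0|G(0))<\infty$,
\begin{equation}\label{res1}
\sup_{t\ge0}H(F(t)|G(t))\le3H_0,\qquad
\int_0^\infty\big\||v|^2(F-G)(t)\big\|_{L^1}^2\,dt\le CH_0(1+H_0),
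\end{equation}
and
\begin{equation}\label{res2}
\lim_{t\to\infty}\|F(t)-G(t)\|_{L^1(\Omega\times\R^3)}=0 .
\end{equation}
In particular, if $g$ is stationary (respectively time-periodic), then $G$ is the only stationary (respectively time-periodic, with that period) entropy solution.
\end{theorem}

\begin{remark}
1. No smallness, boundedness, regularity or positivity is required of $F$, and $\Omega$ need not be convex.

2. The stability argument extends to walls that reflect all but a fixed fraction of the particles; see Remark \ref{walls}. It does not cover impermeable walls. The rate in \eqref{res1} is an integrated one, and we do not claim a pointwise rate in \eqref{res2}.
\end{remark}

Section \ref{sec2} constructs $G$. Section \ref{sec3} contains the Lyapunov estimate, from which Theorem \ref{main} is deduced in Section \ref{sec4}. Appendix \ref{appA} concerns the existence of entropy solutions, and Appendix \ref{appB} proves \eqref{key}.

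\section{Existence of a solution near the Maxwellian}\label{sec2}
This section is perturbative. We give the details because we need two-sided bounds on $G$.

\begin{theorem}\label{ref}
For every $\delta\in(0,\frac12)$ there is $\delta_0>0$ such that, under \eqref{g}, problem \eqref{BE} has a mild solution $G$ on $\R\times\Omega\times\R^3$ with
\begin{equation}\label{G}
|\log(G/M)|\le\delta\jv^2 .
\end{equation}
It is invariant under every time translation that leaves $g$ invariant.
\end{theorem}

In this section constants may depend on $\delta$. Set $W=\jv^{-4}e^{\delta|v|^2/2}M$ and $\|u\|_W=\|u/W\|_{L^\infty}$. Write $Q(M,u)+Q(u,M)=\mathsf Ku-\nu_0u$, where $\nu_0=\nu(M)$ is comparable to $\jv$. We quote the following from Guo \cite{Guo}. In his variables $u=\sqrt M f$, and the weight is $(1+|v|^2)^2e^{\theta|v|^2}$ with $\theta=\frac14-\frac\delta2$.

\begin{lemma}\label{guo}
One has $\|\mathsf Ku\|_W\le C\|u\|_W$ and $Q^\pm(W,W)\le C\nu_0W$. The solution operator $U(t)$ of $Tu+\nu_0u=\mathsf Ku$, $u|_{\Sigma_-}=0$, satisfies $\|U(t)u\|_W\le Ce^{-ct}\|u\|_W$.
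\end{lemma}

\begin{proof}[Proof of Theorem \ref{ref}]
Given a source $S$, solve $Tu_1+\nu_0u_1=S$, $u_1|_{\Sigma_-}=g-M$, along characteristics, and put
\[
u(t)=u_1(t)+\int_{-\infty}^tU(t-t')\,\mathsf Ku_1(t')\,dt'.
\]
Then $Tu+\nu_0u-\mathsf Ku=S$ and $\|u\|_W\le C(\|S/\nu_0\|_W+\|g-M\|_W)$. If $\delta_0\le\delta/4$, then $\|g-M\|_W\le C\delta_0$. For small $\delta_0$, the contraction principle with $S=Q(u,u)$ gives a solution $G=M+u$ with $\|u\|_W\le C\delta_0$. Uniqueness of the fixed point gives the invariance.

We next show that the negative part $G_-$ vanishes. We have $\nu(G)\ge\nu_0/2$ and
\[
Q^+(G,G)\ge-Q^+(G_-,|G|)-Q^+(|G|,G_-).
\]
Moreover $|G|\le M+C\delta_0W$ and $Q^+(M,W)+Q^+(W,M)=\mathsf KW+M\nu(W)\le CW$. Integration along characteristics from $\Sigma_-$ yields
\[
G_-\le C(\jv^{-1}+\delta_0)\|G_-\|_W\,W .
\]
Fix $R$ with $C/R\le\frac14$. For small $\delta_0$ we have $G>0$ on $\{|v|\le R\}$, hence $\|G_-\|_W\le\frac12\|G_-\|_W$ and $G\ge0$.

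Finally, $G\le M(1+C\delta_0e^{\delta|v|^2/2})\le Me^{\delta\jv^2}$. For $|v|\ge1$, the integral of $\nu(G)$ over a characteristic segment is bounded, so $G\ge cMe^{-\delta_0\jv^2}$. This gives the lower bound in \eqref{G} outside a ball depending on $\delta$. Inside that ball it follows from $|u|\le C\delta_0M$.
\end{proof}

\section{A priori estimates for the relative entropy}\label{sec3}
Let $F$ be an entropy solution, and let $G$ be a solution with the same $g$ which satisfies \eqref{G} with $\delta\le10^{-3}$. From now on constants do not depend on $\delta$. We introduce the fixed weights
\[
K=e^{\jv^2/100},\qquad \Phi=32K^2M,\qquad \Psi=2K\Phi,\qquad \omega=M/K,\qquad M_1=K^{1/4}M.
\]
Their logarithms are collision invariants; for instance $\Phi\Phi_*=\Phi'\Phi_*'$. We also set
\[
\psi=\log\frac GM,\quad s=\frac FG,\quad f=\min(s,2)-1,\quad\beta=\min(F,\Phi),\quad\Theta=(F-\Phi)_++\omega f^2 .
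\]

At a given point $(t,x)$, let $X=\{v:F\ge\Phi\}$ and $\chi=1-\one_X$. A collision is \emph{regular} if none of its four velocities is in $X$, and \emph{singular} otherwise. Put $b=GG_*$ and $b'=G'G_*'$. Let $\Gamma=b/b'$ on regular collisions and $\Gamma=1$ on singular ones. The two dissipation terms are
\[
\D=\frac14\int\dd\dm,\quad\text{where }\dd=h(a|\Gamma a')+h(a'|a/\Gamma),\qquad\text{and}\qquad \N=\int|v|^2\Theta\,dv .
\]
Both vanish when $F=G$. Abbreviating $j=j(a,a')$, we have
\begin{equation}\label{dj}
\dd=j-(a-a')\log\Gamma+(\Gamma-1)a'+(\Gamma^{-1}-1)a .
\end{equation}
In particular, $\dd=j$ on singular collisions.

\begin{proposition}\label{prop}
There exist $\delta,\lambda>0$, depending only on $\Omega$, such that \eqref{G} implies
\[
H(F(t)|G(t))+\int_0^t\!\!\int_\Omega(\D+\lambda\N)\le3H(F_0|G(0))\qquad\text{for all }t\ge0 .
\]
\end{proposition}

The lemmas below are pointwise in $(t,x)$. They hold wherever $\int\jv^2F\,dv$ and $D(F)$ are finite, which by \eqref{ent} is almost everywhere. We write $\Lambda=\jv^2+\langle v_*\rangle^2$.

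\begin{lemma}\label{basic}
There hold
\begin{gather}
|\log(b/b')|\le2\delta\Lambda,\qquad b,b'\le M_1M_{1*},\qquad|b-b'|\le C\delta M_1M_{1*},\label{b1}\\
2G\le\Phi,\qquad \chi s\le32K^3,\qquad\chi|s-1|\le32K^3|f|,\label{b2}\\
\Big(\int\jv K^3M_1|f|\,dv\Big)^2\le C\N,\label{b3}\\
\jv^2\Theta\le Ch(F|G).\label{b4}
\end{gather}
\end{lemma}
\begin{proof}
The first two lines follow from \eqref{G} and $MM_*=M'M_*'$. The Cauchy--Schwarz inequality gives \eqref{b3}, because $\jv^2K^6M_1^2/(|v|^2\omega)$ is integrable on $\R^3$. For \eqref{b4}, use $h(F|G)\ge G(\sqrt s-1)^2\ge Gf^2/6$ and $h(F|G)\ge(F-\Phi)_+\log(\Phi/G)$.
\end{proof}

The next lemma is \eqref{key}. Its proof is independent of the rest of the paper and is given in Appendix \ref{appB}.

\begin{lemma}\label{keylem}
For every $F=F(v)\ge0$ with $\int\jv^2F\,dv<\infty$,
\[
\int\jv^2\chi\,(a+a')\dm\le C\big(E(F)+D(F)\big).
\]
\end{lemma}

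We shall also use Carleman's parametrization $v'=v_*+p$, $v_*'=v_*+q$, $v=v_*+p+q$, where $p\perp q$. In these variables
\begin{equation}\label{carl}
d\mathfrak m=\frac{dv_*\,dq\,d_{q^\perp}p}{\pi|q|}=\frac{dv_*\,dp\,d_{p^\perp}q}{\pi|p|},
\end{equation}
where $d_{q^\perp}p$ is the area measure on the plane $q^\perp$. Call a collision \emph{transversal} if $|p|,|q|\ge|v-v_*|/2$. This holds for half of all $\sigma$, and it implies $|p|,|q|\le\frac{\sqrt3}2|v-v_*|$. For $\varphi\ge0$ and fixed $v_*$, \eqref{carl} gives
\begin{equation}\label{cv}
\iint_{\text{transversal}}|v-v_*|(\varphi'+\varphi_*')\,d\sigma dv\le C\int|w-v_*|\varphi(w)\,dw .
\end{equation}
The same holds with $v$ and $v_*$ interchanged.

We can now bound the rate of singular collisions. Define
\[
\mu=\int_X\jv^3\min(F,\Psi)\,dv,\qquad \RR=\int_{\rm sing}\big(\jv^2\chi\,(a+a')+\Lambda\Phi\Phi_*\big)\dm .
\]

\begin{lemma}\label{rate}
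If $\delta$ is small enough, then $\RR\le C(\D+\N)$.
\end{lemma}
\begin{proof}
Let $c_0>0$ be a small constant, to be fixed in Step 2.

$\bullet$ Step 1 (the case $\N>c_0$). On regular collisions $a,a'\le\Phi\Phi_*$. Hence \eqref{dj} and \eqref{b1} give $D(F)\le\D+C$. Also $E(F)\le\N+C$. Lemma \ref{keylem} yields $\RR\le C(1+\D+\N)\le C(\D+\N)$.

$\bullet$ Step 2 (the excess when $\N\le c_0$). We claim that
\begin{equation}\label{exc}
\mu+\int_X\jv F\,dv\le C(\D+\N).
\end{equation}
For $v\in\R^3$, let $\mathcal C_v$ be the set of $(v_*,\sigma)$ such that the collision is transversal and
\[
|v_*|\le R_0,\qquad |v'|,|v_*'|\ge1,\qquad F_*\ge G_*/2 .
\]
We measure it with $|v-v_*|\,dv_*d\sigma$. The transversal collisions with $|v_*|\le R_0$ have measure at least $cR_0^3\jv$. By \eqref{cv}, the second condition removes at most $C\jv$. Fix $R_0$ so that at least $2\jv$ remains. On the set $\{|v_*|\le R_0,\ F_*<G_*/2\}$, the integral of $|v_*|^2$ is at most $C\N$. So this set has small volume, and we may fix $c_0\le1$ such that $\mathcal C_v$ has measure at least $\jv$.

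Let $Y=\{|w|\ge1:F(w)\ge2G(w)\}$, and take $v\in X$ and $(v_*,\sigma)\in\mathcal C_v$. The collision is singular, and $F_*\ge c$. If neither $v'$ nor $v_*'$ is in $Y$, then for small $\delta$
\[
a\ge\frac{\Phi G_*}{8G'G_*'}\,a'\ge4K^2e^{-3\delta\Lambda}a'\ge2Ka',
\]
so $\jv^2F\le Cj$ by \eqref{elem}. In all cases $a\le2a'+3j$. Therefore
\begin{align}
\jv^2\min(F,\Psi)&\le Cj+\jv^2\Psi\,\big(\one_Y(v')+\one_Y(v_*')\big),\label{e1}\\
F&\le Cj+Ca'\big(\one_Y(v')+\one_Y(v_*')\big).\label{e2}
\end{align}
By transversality, $|v'|^2\le\frac45|v|^2+C$. Thus $\jv^2\Psi(v)\le C\omega(v')/\langle v'\rangle$, and likewise for $v_*'$. Integrating \eqref{e1} and using \eqref{cv}, we find
\[
\mu\le C\D+C\int_Y\omega\,dv\le C(\D+\N).
\]

Next we integrate \eqref{e2} over $v\in X$ with $|v|\le1$. Both $v'$ and $v_*'$ then lie in the annulus $A_0=\{1\le|w|\le R_0+1\}$, and $F\le C|w|^2\Theta$ on $Y\cap A_0$. Hence
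\[
\int_{X\cap\{|v|\le1\}}F\le C\D+C\int_{Y\cap A_0}F\int_{A_0}F\le C\D+C\N(1+\N).
\]
For $v\in X$ with $|v|>1$ we write $F=\Phi+(F-\Phi)_+$, which contributes at most $\mu+C\N$. This proves \eqref{exc}.

$\bullet$ Step 3 (conclusion when $\N\le c_0$). By symmetry, $\int_{\rm sing}\Lambda\Phi\Phi_*\dm\le C\mu$. Consider a singular collision with $v\notin X$. By \eqref{elem},
\[
\jv^2(a+a')\le Cj+\jv^2\big(a+\min(a',2Ka)\big).
\]
If $v_*\in X$, the last term is at most $2\jv^2\Psi F_*$, whose integral is at most $C\int_X\jv F$.

If $v_*\notin X$, then $a\le\Phi\Phi_*$, $2Ka\le\Psi'\Psi_*'$, and one of $v',v_*'$ is in $X$. With $\tilde F=\one_X\min(F,\Psi)$, it follows that
\[
\min(a',2Ka)\le\min(F'F_*',\Psi'\Psi_*')\le\tilde F'\Psi_*'+\Psi'\tilde F_*' .
\]
Since $\jv^2|v-v_*|\le C\langle v'\rangle^3\langle v_*'\rangle^3$, these collisions contribute at most $C\mu$. We conclude by \eqref{exc}.
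\end{proof}

The first part of the functional \eqref{Lyap} will produce the dissipation
\[
\mathcal P=D(F)+\int\psi\chi\,Q(F)\,dv+\int\frac\beta G\,Q(G)\,dv .
\]

\begin{lemma}\label{prod}
If $\delta$ is small enough, then $\mathcal P\ge\D-C\delta(\D+\N)$.
\end{lemma}
\begin{proof}
Write $\Delta\varphi=\varphi+\varphi_*-\varphi'-\varphi_*'$. By Lemma \ref{keylem} and \eqref{b1}, all collision integrals in $\mathcal P$ converge absolutely. We may therefore symmetrize:
\[
\mathcal P=\frac14\int\mathfrak p\dm,\qquad\mathfrak p=j-(a-a')\Delta(\psi\chi)-(b-b')\Delta(\beta/G).
\]

On a regular collision, $\Delta(\psi\chi)=\log\Gamma$, $a=ss_*b$ and $a'=s's_*'b'$. So \eqref{dj} gives
\[
\mathfrak p=\dd+(b-b')\big[(s-1)(s_*-1)-(s'-1)(s_*'-1)\big].
\]
By \eqref{b1}--\eqref{b3}, the integral of the modulus of the last term is at most $C\delta\N$.

On a singular collision, $j=\dd$. We have $b'-b\ge-2\delta\Lambda b$ and $b\beta/G\le\Phi\Phi_*$, together with the symmetric inequalities. Hence $-(b-b')\Delta(\beta/G)\ge-8\delta\Lambda\Phi\Phi_*$. Since $|\psi|\le\delta\jv^2$, we obtain
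\[
\int_{\rm sing}(\mathfrak p-\dd)\dm\ge-C\delta\RR .
\]
Lemma \ref{rate} finishes the proof.
\end{proof}

We turn to the errors generated by the corrector.

\begin{lemma}\label{corr}
If $\delta$ is small enough, then for every $\eps\in(0,1]$,
\[
\Big|\int v\chi\,Q(F)\,dv\Big|+\int|v|\jv\,\omega\,|T(f^2)|\,dv\le C(\eps+\delta)\N+C\eps^{-1}\D .
\]
\end{lemma}
\begin{proof}
Regular collisions do not contribute to the first term, because $\Delta v=0$. On singular ones, \eqref{elem} gives
\begin{equation}\label{young}
\jv|a-a'|\le\eps\jv^2(a+a')+\eps^{-1}\dd .
\end{equation}
So the first term is at most $\eps\RR+4\eps^{-1}\D$.

For the second term, the chain rule along characteristics gives
\[
T(f^2)=\frac{2f}G\one_{\{s<2\}}\iint|v-v_*|\big[a'-a-s(b'-b)\big]\,d\sigma dv_* .
\]
Set $\zeta=|v|\jv\omega/G$, so that $\zeta\le C|v|K^{-3/4}\le C$. Note that $s<2$ implies $v\notin X$. By \eqref{young} and \eqref{b1}, singular collisions contribute at most $C(\eps+\delta)\RR+C\eps^{-1}\D$.

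On regular collisions we have $a/\Gamma=ss_*b'$, and thus
\[
a'-a-s(b'-b)=(a'-a/\Gamma)+s(s_*-1)(b'-b)=:J_1+J_2 .
\]
By \eqref{b1}--\eqref{b3}, the contribution of $J_2$ is at most $C\delta\N$. By \eqref{elem}, $|J_1|\le\dd+2(\dd\,ss_*b')^{1/2}$. Hence, for $s<2$,
\[
\zeta|f||J_1|\le C\eps^{-1}\dd+C\eps\,\zeta^2f^2M_1\,(K^3M_1)_* .
\]
As $\jv\zeta^2M_1\le C|v|^2\omega$, the integral of the right side is at most $C\eps^{-1}\D+C\eps\N$. It remains to apply Lemma \ref{rate}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
The density of the functional \eqref{Lyap} is
\[
\eta^\lambda=h(F|G)+\psi(F-\Phi)_+-\lambda(x\cdot v)\Theta .
\]
It follows from \eqref{b4} that
\begin{equation}\label{equiv}
|\eta^\lambda-h(F|G)|\le C_0(\delta+\lambda)\,h(F|G).
\end{equation}
We decompose $\eta^\lambda=h_\lambda+\Xi$, where $h_\lambda$ is as in Definition \ref{def} and
\[
\Xi=G-M-\psi\beta+\lambda(x\cdot v)(\beta-\omega f^2).
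\]
The function $\Xi$ is bounded by a Gaussian and is absolutely continuous along almost every characteristic, with
\[
T\Xi=Q(G)-\frac\beta GQ(G)-\psi\chi Q(F)+\lambda|v|^2(\beta-\omega f^2)+\lambda(x\cdot v)\big(\chi Q(F)-\omega T(f^2)\big).
\]
By Lemma \ref{keylem} and \eqref{ent}, $T\Xi\in L^1((0,t)\times\Omega\times\R^3)$. So Green's formula applies to $\Xi$. Adding it to \eqref{ent} and using $\int Q(G)\,dv=0$, we get
\begin{equation}\label{bal}
\mathcal E^\lambda(t)+\int_0^t\!\!\int_\Omega\D^\lambda+\int_0^t\!\!\iint_{\partial\Omega\times\R^3}\eta^\lambda\,v\cdot n\le\mathcal E^\lambda(0),
\end{equation}
where
\[
\D^\lambda=\mathcal P+\lambda\N-\lambda\int(x\cdot v)\big(\chi Q(F)-\omega T(f^2)\big)\,dv .
\]
Lemmas \ref{prod} and \ref{corr} show that, for some $C_1\ge1$,
\[
\D^\lambda\ge\big(1-C_1\delta-C_1\lambda\eps^{-1}\big)\D+\big(\lambda-C_1\lambda\eps-C_1\delta\big)\N .
\]
Choose $\eps=1/(4C_1)$, then $\lambda\le\eps/(4C_1)$, and then $\delta\le\lambda/(4C_1)$. We take $\lambda$ and $\delta$ so small that the lemmas apply and $C_0(\delta+\lambda)\le\frac12$. Then
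\[
\D^\lambda\ge\tfrac12(\D+\lambda\N),\qquad\tfrac12h(F|G)\le\eta^\lambda\le\tfrac32h(F|G).
\]
In particular $\eta^\lambda\ge0$ on $\Sigma_+$. On $\Sigma_-$ we have $F=G$ and $\eta^\lambda=0$. So the boundary term in \eqref{bal} is nonnegative, and the proposition follows.
\end{proof}

\section{Global stability and uniqueness}\label{sec4}
\begin{proof}[Proof of Theorem \ref{main}]
Take $\delta$ and $\lambda$ from Proposition \ref{prop}, and then $\delta_0$ and $G$ from Theorem \ref{ref}. None of these depends on $F$. Since $H(F_0|M)<\infty$, the datum has finite mass and energy, and \eqref{G} gives $H_0<\infty$. The first bound in \eqref{res1} is contained in Proposition \ref{prop}.

Let $N(t)=\int_\Omega\N\,dx$. The proposition and \eqref{b4} give $\int_0^\infty N\,dt\le CH_0$ and $\sup_tN\le CH_0$. Since $|F-G|\le(F-\Phi)_++\Phi|f|$, the Cauchy--Schwarz inequality yields
\[
\big\||v|^2(F-G)\big\|_{L^1}\le N+CN^{1/2}.
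\]
This proves the second bound in \eqref{res1}.

To prove \eqref{res2}, set $y(t)=\iint|v|^2\omega f^2\,dvdx$. Then $y\le N$, so $y$ is integrable on $(0,\infty)$. As $f=0$ on $\Sigma_-$, Green's formula and Lemma \ref{corr} with $\eps=1$ give
\[
y(t)\le y(t')+C\int_{t'}^t\!\!\int_\Omega(\D+\N),\qquad t'\le t .
\]
Averaging over $t'\in[t-1,t]$, we see that $y(t)\to0$. Hence $F(t)-G(t)\to0$ in measure on bounded subsets of $\Omega\times\R^3$. By the entropy bound, the family $\{F(t)\}_{t\ge0}$ is uniformly integrable and has bounded energy. Vitali's theorem gives \eqref{res2}.

Finally, the bounds \eqref{G} justify the entropy and momentum balances for $G$, so $G$ is itself an entropy solution. If $F$ and $G$ are both stationary, or have a common period, then \eqref{res2} forces $F=G$.
\end{proof}

\begin{remark}\label{walls}
Consider the boundary condition $F|_{\Sigma_-}=\mathcal A(F|_{\Sigma_+})+g$, where $\mathcal A$ is a positive linear operator of norm at most $1-\alpha<1$ between the spaces $L^1(\Sigma_\pm;|v\cdot n|)$. This includes non-isothermal Maxwell reflection with condensation coefficient $\alpha$. Suppose that this problem has a solution $G$ satisfying \eqref{G}, and that $F$ is a solution satisfying \eqref{ent} with finite boundary integrals.

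Since $h$ is convex and homogeneous, $h(\mathcal AF+g|\mathcal AG+g)\le\mathcal Ah(F|G)$. If $C_0(\delta+\lambda)\le\alpha/4$, then by \eqref{equiv} the boundary term in \eqref{bal} is at least $\frac\alpha2\int_0^t\int_{\Sigma_+}h(F|G)\,v\cdot n$. This also bounds the incoming flux of $|v|^2\omega f^2$. So \eqref{res1} and \eqref{res2} remain true, with $\delta$ and $C$ depending on $\Omega$ and $\alpha$.
\end{remark}

\appendix
\section{Existence of entropy solutions}\label{appA}
Renormalized solutions of \eqref{BE} are constructed in \cite{Ha,JZ} by the scheme of \cite{DL,DL2}; see also \cite{Mi} for the traces. One replaces $Q$ by $Q_k=(1+k^{-1}\int F\,dv)^{-1}\tilde Q_k$, where $\tilde Q_k$ has a truncated kernel, and approximates the data in $L^1$ and in relative entropy. We quote the following conclusions, valid along a subsequence of the approximate solutions $F_k$.
\begin{itemize}
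\item $F_k(t)\rightharpoonup F(t)$ in $L^1$ for every $t$, where $F\in C([0,\infty);L^1)$ satisfies Definition \ref{def}(i).
\item The outgoing traces converge weakly in $L^1$ on bounded time intervals.
\item $\int_0^t\int D(F)\le\liminf_k\int_0^t\int D_k(F_k)$, where $D_k$ is the entropy production of $Q_k$.
\end{itemize}

The operator $Q_k$ conserves mass, momentum and energy at each point. Multiplying the equation for $F_k$ by $\log(F_k/M)-\lambda x\cdot v$, we obtain \eqref{ent} for $F_k$, with $D_k$ in place of $D$. Now
\[
h_\lambda=h(F|Me^{\lambda x\cdot v})+M-Me^{\lambda x\cdot v}
\]
is the sum of a nonnegative convex function of $F$ and a fixed rapidly decaying function. Hence the term at time $t$ and the outgoing flux are weakly lower semicontinuous, as is the integral of $E(F)$. The initial term and the incoming flux converge. This gives \eqref{ent} for $F$.

\section{Estimates of the collision rate}\label{appB}
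We first bound the rate of collisions in which $a'$ is at most a fixed multiple of $F_*$.

\begin{lemma}\label{balanced}
Let $F=F(v)\ge0$ with $\int\jv^2F\,dv<\infty$. For all $m>0$, $R\ge1$ and $\eps\in(0,1]$,
\[
I:=\int a'\,\one_{\{a'\le mF_*\}}\one_{\{|v|\le R\}}\dm\le CR^2\big(\eps^{-1}mE(F)+\eps D(F)\big).
\]
\end{lemma}
\begin{proof}
We may assume that $D(F)<\infty$ and $\rho=\int F>0$, and we may restrict the integral to $F_*>0$. In the variables \eqref{carl}, set
\[
\theta=E(F)/\rho,\qquad\ell_0=6(\sqrt\theta+|v_*|),\qquad\gamma=F(v_*+q)/F_* .
\]
By symmetry it suffices to integrate over $|p|\le|q|$. We split this integral as $I_1+I_2+I_3$, corresponding to the regions
\[
\{|q|<2|v_*|\},\qquad\{|q|\ge2|v_*|,\ \gamma>\eps\ell_0^2\},\qquad\{|q|\ge2|v_*|,\ \gamma\le\eps\ell_0^2\}.
\]

$\diamond$ Estimate of $I_1$. Here $|v-v_*|\le3|v_*|$. So $v$ ranges over a set of volume at most $C\min(R,|v_*|)^3\le CR^2|v_*|$. Since $a'\le mF_*$, we get $I_1\le CR^2mE(F)$.

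$\diamond$ Estimate of $I_2$. Put $y=v_*+q$. Then $|q|\le2|y|$, $|v_*|\le|y|$, and $a'\le mF_*\le mF(y)/(\eps|v_*|^2)$. The disc $|p|\le|q|$ has area $\pi|q|^2$. Hence
\[
I_2\le\frac{Cm}\eps\int|y|F(y)\int_{|v_*|\le|y|}\frac{dv_*}{|v_*|^2}\,dy\le\frac{Cm}{\eps}E(F).
\]

$\diamond$ An inequality on planes. Fix $v_*$ and $q$. On the plane $\Pi=v_*+q^\perp$ we write $y=v_*+p$ and define
\[
A(y)=\gamma F(y)=a'/F_*,\qquad Z=\min(A,m),\qquad S=\{y\in\Pi:A(y)\le m,\ |p|\ge\ell_0\}.
\]
For almost every $(v_*,q)$, the function $Z$ is integrable on $\Pi$. Let $\mathcal W=\{|w|\le2\sqrt\theta\}$. By Chebyshev's inequality, $\int_{\mathcal W}F\ge\frac34\rho$. For $w\in\mathcal W$ and $\ell\in[\ell_0,2\ell_0]$, set
\[
k=\ell\,\frac{q\times(y-w)}{|q\times(y-w)|}.
\]
Since $k\perp q$, the point $y+k$ is in $\Pi$. Since $k\perp y-w$, the pairs $(y+k,w)$ and $(y,w+k)$ are related by a collision. Let
\[
J=j\big(F(y+k)F(w),\,F(y)F(w+k)\big).
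\]

Use polar coordinates on $\Pi$ centered at the projection of $w$. The map $y\mapsto y+k$ then reads
\[
(r,\phi)\mapsto\big(\sqrt{r^2+\ell^2},\ \phi+\arctan(\ell/r)\big).
\]
It is an area-preserving bijection from the punctured plane onto $\{r>\ell\}$. Consequently
\begin{equation}\label{tw1}
\int_\Pi\big(Z(y)-Z(y+k)\big)\,dy=\int_{\{r\le\ell\}}Z\,dy\le\pi\ell^2m .
\end{equation}
In the same way, for fixed $y$, the map $w\mapsto w+k$ is injective and preserves volume. To see this, use cylindrical coordinates about the line $y+\R q$. This map sends $\mathcal W$ into $\{|w|\ge4\sqrt\theta\}$, where $F$ has mass at most $\rho/16$. Thus
\begin{equation}\label{tw2}
\int_{\mathcal W}\big(F(w)-2F(w+k)\big)\,dw\ge\frac\rho2 .
\end{equation}

If $y\in S$, then $Z(y)-Z(y+k)\ge A(y)-A(y+k)$. Also, \eqref{elem} gives
\[
F(w)A(y+k)\le2F(w+k)A(y)+3\gamma J .
\]
If $A(y)>m$, then $Z(y)-Z(y+k)\ge0$. At the remaining points we have $|p|<\ell_0$ and $Z(y)-Z(y+k)\ge-m$. Altogether,
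\[
F(w)\big(Z(y)-Z(y+k)\big)\ge\one_S(y)\Big[A(y)\big(F(w)-2F(w+k)\big)-3\gamma J\Big]-mF(w)\one_{\{|p|<\ell_0\}}.
\]
We integrate over $\Pi\times\mathcal W$, use \eqref{tw1} and \eqref{tw2}, and average in $\ell$. After adding the contribution of the disc $|p|<\ell_0$, we obtain
\begin{equation}\label{plane}
\int_\Pi A\,\one_{\{A\le m\}}\,dy\le Cm\ell_0^2+\frac{C\gamma}{\rho}\,\mathcal J(v_*,q),
\end{equation}
where
\[
\mathcal J(v_*,q)=\frac1{\ell_0}\int_{\ell_0}^{2\ell_0}\!\!\int_{\mathcal W}\int_{|p|\ge\ell_0}J\,d_{q^\perp}p\,dw\,d\ell .
\]

$\diamond$ Estimate of $I_3$. In this region $|q|\le|v-v_*|\le R+|q|/2$, so $|q|\le2R$. By \eqref{plane} and $\gamma\le\eps\ell_0^2$,
\begin{equation}\label{I3}
I_3\le CR^2m\int\ell_0^2F_*\,dv_*+C\eps\int\frac{F_*}\rho\,\ell_0^2\int_{|q|\le2R}\mathcal J(v_*,q)\frac{dq}{|q|}\,dv_* .
\end{equation}
The first term is at most $CR^2mE(F)$.

For the second, fix $v_*$ and exchange the integrations in $p$ and $q$ by \eqref{carl}. The integrand $J$ depends on $q\in p^\perp$ only through its direction, so the radial integration gives a factor $2R^2$. Put $z=y-w$. Then
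\[
|z-p|=|v_*-w|\le\ell_0/3\le|p|/3 .
\]
Thus $|z|\le\frac43|p|$, and the angle $\alpha$ between $p$ and $z$ satisfies $\cos\alpha\ge\sqrt8/3$. The linear map $q\mapsto q\times z/|z|$ from $p^\perp$ to $z^\perp$ has singular values $1$ and $\cos\alpha$. So $q/|q|\mapsto k/|k|$ is a bi-Lipschitz map between the two unit circles, with absolute constants. On $z^\perp$ the area element is $\ell\,d\ell\,d\phi$, and $\ell\ge\ell_0$. It follows that
\[
\int_{|q|\le2R}\mathcal J\,\frac{dq}{|q|}\le\frac{CR^2}{\ell_0^2}\iiint j\big(F(w+z+k)F(w),\,F(w+z)F(w+k)\big)\frac{d_{z^\perp}k\,dz\,dw}{|z|}.
\]
By \eqref{carl}, the last integral equals $4\pi D(F)$. So the second term in \eqref{I3} is at most $CR^2\eps D(F)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{keylem}]
If $a>2Ka'$ or $a'>2Ka$, then $\jv^2(a+a')\le Cj(a,a')$ by \eqref{elem}. These collisions contribute at most $CD(F)$.

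On the remaining collisions with $F(v)<\Phi(v)$, we have $a+a'\le3Ka'$ and $a'\le\Psi F_*$. For an integer $R\ge1$, consider the shell $R-1\le|v|<R$. There
\[
K\le K_R:=e^{(1+R^2)/100},\qquad\Psi\le m_R:=Ce^{-R^2/3}.
\]
We apply Lemma \ref{balanced} with $m=m_R$ and $\eps=K_R^{-2}$, and sum over $R$. The remaining collisions thus contribute at most
\[
C\sum_{R\ge1}R^4\big(K_R^3m_RE(F)+K_R^{-1}D(F)\big)\le C\big(E(F)+D(F)\big).\qedhere
\]
\end{proof}

\end{document}
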